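\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{indentfirst}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title{\Large \bf Optimal discretization of high dimensional spheres based on projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\noindent {\bf Abstract:} The space $\ell_2^d$ embeds in $\ell_1^N$ with distortion $1+\eps$ as soon as $N\ge Cd/\eps^2$. The same number of points suffices for spherical cap discrepancy $\eps$, and the same number of hyperplanes suffices to approximate all angles within $\eps$. We prove that in high dimensions none of these three bounds can be improved by more than a constant factor. The lower bound applies to every construction, extends to $\ell_p^N$ for $1\le p<2$, and has no logarithmic loss when $1/\eps$ is at most a fixed power of $d$. We also show that this range is exact. For all $\eps\ge e^{-d/4}$ the optimal $N$ lies between two constant multiples of $d/\eps^2$, each divided by a positive power of $2+\log(1/\eps)/\log d$. The proof integrates one-dimensional projections over random directions in closed form, with the law of the directions adapted to the point set.
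}

\section{Introduction}
Finite point sets often stand in for the uniform distribution on a sphere, and they are usually required to look uniform along every direction. Let $\sigma$ be the uniform probability measure on the unit sphere $\Sp$ of $\R^d$, and let $\mu$ be a probability measure on $\Sp$ with at most $N$ atoms. Consider the three errors
\begin{align}
D_p(\mu)&=\sup_{\alpha\in\Sp}\Big|\int|\sqrt d\,\alpha^\top x|^p\,d(\mu-\sigma)(x)\Big|,\qquad 1\le p<2,\label{1.1}\\
D_{\rm cap}(\mu)&=\sup_{\alpha\in\Sp,\ s\in\R}\big|(\mu-\sigma)\{x:\alpha^\top x\le s\}\big|,\label{1.2}\\
D_{\rm ang}(\mu)&=\sup_{\alpha_1,\alpha_2\in\Sp}\Big|\mu\{x:(\alpha_1^\top x)(\alpha_2^\top x)<0\}-\frac{\angle(\alpha_1,\alpha_2)}{\pi}\Big|.\label{1.3}
\end{align}
The first measures the distortion of a linear embedding of $\ell_2^d$ in $\ell_p^N$. The second is the spherical cap discrepancy. The third measures how well the hyperplanes $x^\perp$ tessellate the sphere. Random constructions make each error at most $\eps$ with $N=Cd/\eps^2$. This raises the question
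$$\text{is } N\ge cd/\eps^2 \text{ necessary for every construction when $d$ is large?}$$
As far as we know, it was open for all three errors, even for fixed $\eps$ and $d\to\infty$.

Each problem has its own literature. For embeddings, Figiel, Lindenstrauss and Milman (1977) proved the upper bound with an extra factor $\log(1/\eps)$, which Gordon (1985) removed. Paouris, Valettas and Zinn (2017) analysed the dependence on $\eps$ for random subspaces. For caps the upper bound is a consequence of Vapnik--Chervonenkis theory. For tessellations see Plan and Vershynin (2014), Oymak and Recht (2015), and Bilyk and Lacey (2017). When $d$ is fixed and $\eps\to0$, fewer points suffice, and the correct powers of $\eps$ are known; see Beck (1984) for caps, and Bourgain, Lindenstrauss and Milman (1989), Matou\v{s}ek (1996) and Siegel (2025) for $p=1$. Those results have constants depending on $d$ and do not answer the question. For $d\ge C\log(1/\eps)$, Li, Wang and Woodruff (2021) showed that some $d$-dimensional subspaces of $L_p$ need $\eps^{-2}/{\rm polylog}(1/\eps)$ coordinates. Two recent preprints, which we cite from memory and do not use, come closest. Li (2026) raises the last bound to $d\eps^{-2}/{\rm polylog}(d/\eps)$, again for a worst-case subspace. Dick (2026) shows that the exponent $2$ cannot be lowered in the bound $Cd/\eps^2$ of Heinrich et al.\ (2001) for the star discrepancy.

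Two classical approaches to lower bounds show where the difficulty lies. The first is counting. Any $d$ points lie on a hyperplane, so $D_{\rm cap}\ge d/(2N)$ for equal weights. Hinrichs (2004) obtained bounds of this order for much more general classes of sets. This gives the right power of $d$ but only the first power of $1/\eps$.

The second approach averages the squared error over uniformly random half-spaces. The average has a closed form (Stolarsky, 1973), which can be bounded from below (Beck, 1984); see Brauchart, Dick and Pillichshammer (2026) for its behavior in high dimensions. However, independent uniform points have mean squared error at most $1/N$ on each half-space. Hence no average chosen in advance can give a bound better than $N^{-1/2}$, and the factor $\sqrt d$ is lost.

Our purpose is to recover this factor. We start from the idea behind the heteroscedasticity test of Tan, Jiang, Guo and Zhu (2018), which goes back to Escanciano (2006). A multivariate discrepancy is examined through the process of its one-dimensional projections, and the direction is integrated out in closed form. In those papers the direction is uniform. Here it is Gaussian, with a mean and a covariance matrix at our disposal. The integral remains explicit, and the covariance matrix is then adapted to the point set. With $A=\log N/\log d$, we obtain that for $3\le d\le N\le e^d$ the smallest possible value of each of the three errors lies between
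\begin{equation}\label{1.4}
cA^{-24}\sqrt{d/N}\qquad\text{and}\qquad CA^{-1/5}\sqrt{d/N}.
\end{equation}
Thus the answer to the question is affirmative, and the rate $\sqrt{d/N}$ is optimal exactly when $N$ is polynomial in $d$.

Several ingredients have relatives elsewhere. Gaining a dimensional factor from a Hessian matrix is in the spirit of Subag (2021). Exponential sums with square exponents and a zero of high order appear in Borwein, Erd\'elyi and K\'os (1999). The removal of a few outlying points is related to Dunagan and Vempala (2004). The positivity of moment tensors is the argument of Welch (1974).

Section 2 constructs the test functions. Section 3 states the main results. Section 4 applies them to embeddings, zonotopes, caps and tessellations. Section 5 discusses what remains open. The Appendix lists the standard facts we use and gives the proofs.

\section{Test construction}
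Throughout, $d\ge3$, $\nu=\mu-\sigma$, and $D$ denotes any one of the errors (\ref{1.1})--(\ref{1.3}). For $D_{\rm cap}$ and $D_{\rm ang}$ we put $p=0$. The positive constants $c,C,C_1,\dots$ depend only on $p$. We write $g$ for a standard normal vector in $\R^d$, $\gamma$ for a standard normal variable, and $\|\cdot\|_F$ for the Euclidean norm of a matrix or tensor.

Let $h(z)=1-e^{-|z|}$ if $p=0$, and $h(z)=|z|^p$ if $1\le p<2$. The usual Fourier representations of these functions can be written as
$$h(z)=\int_0^\infty\{1-\cos(\sqrt{2t}\,z)\}\,\lambda(dt),$$
where
$$\lambda(dt)=\frac{2\,dt}{\pi\sqrt{2t}\,(1+2t)}\quad(p=0),\qquad \lambda(dt)=c_p\,t^{-1-p/2}\,dt\quad(1\le p<2),$$
with $c_p>0$. For $v\ge0$ define
\begin{equation}\label{2.1}
u(z,v)=E\,h(z+\sqrt v\,\gamma)=\int_0^\infty\{1-e^{-tv}\cos(\sqrt{2t}\,z)\}\,\lambda(dt).
\end{equation}
Then
\begin{equation}\label{2.2}
|u(z,v)-u(z,v')|\le u(0,|v-v'|)\le(1+|v-v'|)^{p/2}.
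\end{equation}
Averaging the projections over a Gaussian direction gives the following bound.

\begin{lemma}\label{lem1}
For every $y\in\R^d$ and every positive semidefinite matrix $Q$,
$$\Big|\int u(y^\top x,\,x^\top Qx)\,d\nu(x)\Big|\le2D\Big(1+\frac{|y|^2+\tr Q}{d}\Big).$$
\end{lemma}

We would like to differentiate this inequality in $Q$ at the identity matrix. Let
$$a(z)=\partial_vu(z,1)=\int_0^\infty te^{-t}\cos(\sqrt{2t}\,z)\,\lambda(dt),$$
which is a bounded function. For a Borel set $G\subset\Sp$, let $\mu_G$ be the restriction of $\mu$ to $G$, and define
\begin{equation}\label{2.3}
H_G(y)=\int a(y^\top x)\Big(xx^\top-\frac{I}{d}\Big)\,d(\mu_G-\sigma)(x).
\end{equation}
For $G=\Sp$ this is the traceless part of the derivative. We can perturb $I$ by matrices of norm $\|\cdot\|_F$ about $\sqrt d$. This suggests that $\sqrt d\,\|H_G(y)\|_F$ is at most of order $D$, whereas $N$ atoms should force $\|H_G(y)\|_F$ to be at least of order $N^{-1/2}$.

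A bound on a function does not in general bound its derivative. The next lemma provides a finite difference formula whose error is controlled by a nonnegative test function of the same family.

\begin{lemma}\label{lem2}
Let $r\ge2$ be even. There are numbers $c_0=1$ and $c_1,\dots,c_r\in[-2,2]$ such that $R(s)=\sum_{j=0}^rc_je^{-j^2s}$ has the following properties.\\
(1) $R(0)=0$, and $R$ decreases on $(-\infty,0]$ and increases on $[0,\infty)$.\\
(2) $R(s)\le1$ for $s\ge0$, and $R(s)\ge1/2$ for $s\ge4$.\\
(3) $R(s)\le r!\,|s|^r\max(1,e^{-r^2s})$ for all $s\in\R$.
\end{lemma}

Integrating $R$ gives the formula we need:
\begin{equation}\label{2.4}
s=\sum_{j=1}^r\frac{c_j}{j^2}\,(e^{-j^2s}-1)+\int_0^sR,\qquad \Big|\int_0^sR\Big|\le|s|R(s).
\end{equation}

\begin{remark}
It matters that we perturb the covariance and not the mean. A shift of $y$ of length $\sqrt d$ changes $y^\top x$ by an approximately normal amount, and cutting off its tails costs a logarithm. A traceless change of $Q$ of norm $\sqrt d$ changes $x^\top Qx$ by only $O(d^{-1/2})$ for most $x$.
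\end{remark}

\section{Main results}
The first theorem makes the differentiation rigorous, at the price of discarding a small part of $\mu$. It holds for every probability measure $\mu$ on $\Sp$.

\begin{theorem}\label{thm1}
Let $r\ge2$ be even and $d\ge16r^8$. Put $\beta=C_1r(D+d^{-r/8})$, where $C_1$ is a sufficiently large constant. Then there is a Borel set $G\subset\Sp$ with $\mu(\Sp\setminus G)\le\beta$ such that
$$\sqrt d\,\|H_G(y)\|_F\le Cr^4\beta\Big(1+\frac{|y|^2}{d}\Big)\qquad\text{for all }y\in\R^d.$$
\end{theorem}

Now let $\mu$ have at most $N$ atoms and no other mass. Averaging $\|H_G(y)\|_F^2$ over a Gaussian $y$ leads to the lower bound. Recall that $A=\log N/\log d$.

\begin{theorem}\label{thm2}
Let $3\le d\le N\le e^d$. Every probability measure $\mu$ supported on at most $N$ points of $\Sp$ satisfies
$$D\ge cA^{-24}\sqrt{d/N}.$$
\end{theorem}

No assumption is made on the positions of the points or on their weights. For $N\le d^{A_0}$ with $A_0$ fixed, the bound has the same order as the error of a random construction. The next theorem shows that a factor decreasing in $A$ cannot be avoided.

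\begin{theorem}\label{thm3}
Let $N\ge d\ge3$. There is a probability measure $\mu$ supported on at most $N$ points of $\Sp$ with
$$D\le CA^{-1/5}\sqrt{d/N}.$$
For $D_{\rm cap}$ and $D_{\rm ang}$, it can be taken to give equal weights to $N$ points.
\end{theorem}

Theorems \ref{thm2} and \ref{thm3} together give (\ref{1.4}). In particular, along any sequence with $d\to\infty$ and $N\ge d$, the smallest error is of order $\sqrt{d/N}$ if and only if $\log N/\log d$ stays bounded. All proofs are in the Appendix.

\section{Applications}
\subsection{The optimal number of points}
For $1\le p<2$, let $N_p(d,\eps)$ be the least $N$ for which some linear map $V:\R^d\to\R^N$ satisfies
\begin{equation}\label{4.1}
|y|\le\|Vy\|_p\le(1+\eps)|y|\qquad\text{for all }y\in\R^d.
\end{equation}
Let $N_{\rm cap}(d,\eps)$ and $N_{\rm ang}(d,\eps)$ be the least numbers of equally weighted points with $D_{\rm cap}\le\eps$ and $D_{\rm ang}\le\eps$, respectively.

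\begin{theorem}\label{thm4}
Let $d\ge3$, $e^{-d/4}\le\eps\le1/4$ and $B=2+\log(1/\eps)/\log d$. Then each of $N_p(d,\eps)$, $N_{\rm cap}(d,\eps)$ and $N_{\rm ang}(d,\eps)$ lies between
$$cB^{-48}\,\frac d{\eps^2}\qquad\text{and}\qquad CB^{-2/5}\,\frac d{\eps^2}.$$
\end{theorem}

\subsection{Examples}
{\bf Example 1} (Dvoretzky's theorem). Fix $1\le p<2$ and $0<\eps\le1/4$. For $N$ large enough, the largest dimension of a $(1+\eps)$-Euclidean subspace of $\ell_p^N$ lies between $c\eps^2N$ and $C\eps^2N$, where $c$ and $C$ do not depend on $\eps$. Indeed, $B\le3$ once $d\ge1/\eps$. So the dependence on $\eps$ in Gordon's theorem is optimal for these spaces among all subspaces, not only random ones.

{\bf Example 2} (zonotopes). The support function of a sum of segments $\sum_{i\le N}[-v_i,v_i]$ is $\sum_i|v_i^\top y|$. Hence, in the range of Theorem \ref{thm4}, a zonotope lying between the Euclidean balls of radii $1$ and $1+\eps$ needs at least $cB^{-48}d/\eps^2$ segments.

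{\bf Example 3} (subspace embeddings). The space $\ell_2^d$ is isometric to a subspace of $L_p$. Therefore the lower bound applies to embeddings of general $d$-dimensional subspaces of $L_p$ in $\ell_p^N$. For $\eps\ge d^{-A_0}$ it is of order $d/\eps^2$, without logarithms.

{\bf Example 4} (the angle formula). The statistics of Escanciano (2006) and Tan et al.\ (2018) are computed from the identity
\begin{equation}\label{4.2}
\sigma\{x:\alpha_1^\top x\le0,\ \alpha_2^\top x\le0\}=\frac{\pi-\angle(\alpha_1,\alpha_2)}{2\pi}.
\end{equation}
Suppose that a weighted set of $N$ directions reproduces (\ref{4.2}) within $\eps$ for all $\alpha_1,\alpha_2$. Then $D_{\rm ang}\le6\eps$ by inclusion and exclusion. By Theorem \ref{thm2}, no such quadrature rule of polynomial size improves on the order of Monte Carlo.

\section{Conclusion and discussion}
We have shown that $d/\eps^2$ is the correct order for almost isometric embeddings of $\ell_2^d$ in $\ell_p^N$ with $1\le p<2$, for spherical cap discrepancy, and for hyperplane tessellations, precisely when $1/\eps$ is polynomially bounded in $d$. Beyond that range, and up to exponentially small $\eps$, the gain is polynomial in $\log(1/\eps)/\log d$. We have not found the exact power: the exponents $24$ and $1/5$ in (\ref{1.4}) were not optimized and do not match. The lower bound is not claimed for $N>e^d$, and it does not affect the logarithmic gap in Beck's bounds for fixed $d$. Its constant degenerates as $p\to2$, as it must. The star discrepancy is not covered, since boxes are not functions of a single projection.

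\section{Appendix}
\subsection{Standard facts}
\noindent(F1) Under $\sigma$, the variable $Z=\sqrt d\,\alpha^\top x$ has a density bounded by $1$, and $EZ^2=1$, $EZ^4\le3$. By H\"older's inequality, $\kappa_p=E|Z|^p\in[1/3,1]$ for $1\le p<2$. Moreover,
$$\int(\alpha^\top x)^{2\ell}\,d\sigma(x)=\prod_{i=0}^{\ell-1}\frac{2i+1}{d+2i}.$$
Spherical harmonics of degree $j$ are eigenfunctions of $-\Delta_{\Sp}$ with eigenvalue $j(j+d-2)$.

\medskip\noindent(F2) (Janson, 1997.) If $M$ is symmetric with trace zero and $r\ge2$, then $\|g^\top Mg\|_{L^r}\le\sqrt2\,(r-1)\|M\|_F$. If $\phi$ is bounded, $x,x'\in\Sp$, and ${\rm He}_n$ are the monic Hermite polynomials, then
$$E\,\phi(g^\top x)\phi(g^\top x')=\sum_{n\ge0}\frac{\{E\,\phi(\gamma){\rm He}_n(\gamma)\}^2}{n!}\,(x^\top x')^n.$$

\medskip\noindent(F3) (van der Vaart and Wellner, 1996, Sections 2.6 and 2.14.) Intersections of two half-spaces, open or closed, form a class of VC dimension at most $Cd$. For any probability measure $P$ and $0<\eps\le1$, their indicators can be covered by $(C/\eps)^{Cd}$ balls of radius $\eps$ in $L^2(P)$. The empirical measure of $N$ independent points from $P$ deviates from $P$, uniformly over this class, by at most $C\sqrt{d/N}$ in expectation.

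\medskip\noindent(F4) (van der Vaart and Wellner, 1996, Lemmas 2.2.9 and 2.2.10.) Let $X_1,\dots,X_n$ be independent with law $P$. Let $\mathcal F$ consist of $m$ functions with $\|f\|_{L^2(P)}\le\eta$ and $\|f\|_\infty\le b$. Then
$$E\max_{f\in\mathcal F}\Big|\sum_{i\le n}\{f(X_i)-Pf\}\Big|\le C\{\eta\sqrt{n\log(2m)}+b\log(2m)\}.$$

\medskip\noindent(F5) (Gordon, 1985.) If $1\le p<2$, $0<\eps\le1$ and $N\ge C_0d/\eps^2$, then a map $V$ satisfying (\ref{4.1}) exists.

\subsection{Proofs of Theorems}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

{\bf Proof of Lemma 1.} We first show that $f(y)=\int h(y^\top x)\,d\nu(x)$ satisfies
\begin{equation}\label{A1}
|f(y)|\le2D(1+|y|^2/d).
\end{equation}
For $D_p$ we have $|f(y)|\le D(|y|^2/d)^{p/2}$ by homogeneity. For $D_{\rm cap}$, write $h(z)=\int_0^\infty I(|z|>s)e^{-s}\,ds$. The set $\{|y^\top x|>s\}$ is a disjoint union of two half-spaces, so $|f(y)|\le2D$.

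For $D_{\rm ang}$, let $\zeta=\sqrt{2W}g$, where $W$ is standard exponential and independent of $g$. For $x\in\Sp$, the variable $\zeta^\top x$ has density $e^{-|s|}/2$. Hence
$$P\big\{((y+\zeta)^\top x)((y-\zeta)^\top x)<0\big\}=P\{|\zeta^\top x|>|y^\top x|\}=1-h(y^\top x).$$
By (\ref{4.2}), the term $\angle(\alpha_1,\alpha_2)/\pi$ in (\ref{1.3}) is the $\sigma$-measure of the set appearing there. Integrating the last display against $\nu$ therefore gives $|f(y)|\le D$.

Finally, the integral in the lemma equals $Ef(y+Q^{1/2}g)$, and $E|y+Q^{1/2}g|^2=|y|^2+\tr Q$. \hfill$\Box$

\medskip
{\bf Proof of Lemma 2.} Let $W_1,\dots,W_r$ be independent standard exponential variables. By partial fractions, the distribution function of $\sum_jW_j/j^2$ on $[0,\infty)$ is $R(s)=\sum_{j=0}^rc_je^{-j^2s}$, where $c_0=1$ and, for $j\ge1$,
$$c_j=-\prod_{1\le i\le r,\ i\ne j}\frac{i^2}{i^2-j^2},\qquad |c_j|=\frac{2(r!)^2}{(r-j)!\,(r+j)!}\le2.$$
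The mean of the sum is less than $2$, so Markov's inequality gives (2).

Let $\Sigma=\{v\in[0,\infty)^r:\sum_jv_j\le1\}$, which has volume $1/r!$. Then
$$R(s)=(r!)^2s^r\int_\Sigma\exp\Big(-s\sum_{j=1}^rj^2v_j\Big)\,dv.$$
This holds for $s\ge0$ by a change of variables, and hence for all $s$, since both sides are entire. It implies (3). As $r$ is even, it also shows that $R$ decreases on $(-\infty,0]$. On $[0,\infty)$, $R$ increases because it is a distribution function. \hfill$\Box$

\medskip
{\bf Proof of Theorem 1.} Put $\delta=1/(4r^2)$ and $K=4/\delta=16r^2$. For a positive semidefinite matrix $M$ define
$$\tau(M)=\frac{\tr M}{d}+d^{-3/4}\|M\|_F,\qquad \xi_M(x)=x^\top Mx-\frac{\tr M}{d}.$$
Call $M$ \emph{admissible} if it is positive semidefinite and $\tau(M)\le1$. In that case $-1\le\xi_M(x)\le x^\top Mx$.

Let $M$ be admissible, $b\in\{1/2,1\}$ and $0\le j\le r$. The matrix $Q=bI+j^2\delta\{M-(\tr M/d)I\}$ is positive semidefinite and has trace $bd$. Lemma \ref{lem1} gives
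\begin{equation}\label{A2}
\Big|\int u\big(y^\top x,\,b+j^2\delta\xi_M(x)\big)\,d\nu(x)\Big|\le2D(2+|y|^2/d).
\end{equation}
Next, $g^\top\{M-(\tr M/d)I\}g=|g|^2\xi_M(g/|g|)$. The two factors are independent, and $\|\,|g|^2\|_{L^r}\ge d$. By (F2) and $d\ge16r^8$,
\begin{equation}\label{A3}
\int|\xi_M|^r\,d\sigma\le\big(\sqrt2\,r\|M\|_F/d\big)^r\le\big(\sqrt2\,rd^{-1/4}\big)^r\le d^{-r/8}.
\end{equation}

\emph{Step 1: a nonnegative test function.} For $\xi\ge-1$ define
$$T(\xi)=\int_0^\infty e^{-t/2}R(t\delta\xi)\,\lambda(dt)=-\sum_{j=0}^rc_j\,u\Big(0,\frac12+j^2\delta\xi\Big).$$
The second equality follows from (\ref{2.1}) and $\sum_jc_j=R(0)=0$. Clearly $T\ge0$.

By Lemma \ref{lem2}(3), $R(t\delta\xi)\le r!\,(t\delta|\xi|)^re^{t/4}$. Also $\int t^re^{-t/4}\lambda(dt)\le C4^rr!$. Since $(r!)^2(4\delta)^r\le1$, we obtain
\begin{equation}\label{A4}
T(\xi)\le C|\xi|^r.
\end{equation}
If $\xi\ge K$, then $R(t\delta\xi)\ge1/2$ for $t\ge K/\xi$, and so
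\begin{equation}\label{A5}
T(\xi)\ge\frac1{2e}\,\lambda([K/\xi,2])\ge c(\xi/K)^{p/2}\ge c.
\end{equation}
In particular,
\begin{equation}\label{A6}
(1+|\xi|)^{p/2}\le CK\{1+T(\xi)\}\qquad\text{for all }\xi\ge-1.
\end{equation}
Let $M$ be admissible. Apply (\ref{A2}) with $y=0$ and $b=1/2$, and use (\ref{A3}) and (\ref{A4}). This gives $\int T(\xi_M)\,d\mu\le C(rD+d^{-r/8})$. Define
$$O(M)=\{x\in\Sp:x^\top Mx\ge K+1\}.$$
On this set $\xi_M\ge K$, so (\ref{A5}) applies. For $C_1$ large enough we conclude that
\begin{equation}\label{A7}
\int T(\xi_M)\,d\mu\le\beta\quad\text{and}\quad\mu(O(M))\le\beta\qquad\text{for all admissible }M.
\end{equation}

\emph{Step 2: the set $G$.} The function $M\mapsto\mu(O(M))-2\beta\tau(M)$ is upper semicontinuous on the compact set of admissible matrices. Let $M_0$ be a maximizer, and put $G=\Sp\setminus O(M_0)$. By (\ref{A7}), $\mu(\Sp\setminus G)\le\beta$. Comparing with $M=0$ shows that $\tau(M_0)\le1/2$. We claim that
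\begin{equation}\label{A8}
\mu_G(O(M))\le2\beta\tau(M)\qquad\text{for all admissible }M.
\end{equation}
For $\tau(M)\ge1/2$ this follows from (\ref{A7}). Otherwise $M_0+M$ is admissible, because $\tau$ is subadditive, and $O(M_0+M)\supset O(M_0)\cup O(M)$. By the choice of $M_0$,
$$\mu_G(O(M))\le\mu(O(M_0+M))-\mu(O(M_0))\le2\beta\{\tau(M_0+M)-\tau(M_0)\}\le2\beta\tau(M).$$

From now on let $M$ be positive semidefinite with $\|M\|_F\le\sqrt d/2$. Then $\tr M\le d/2$, so $M$ is admissible. For $s\ge1$, let $M_s$ be the part of the spectral decomposition of $M$ with eigenvalues greater than $s$. Then $x^\top Mx\le s+x^\top M_sx$ on $\Sp$, and therefore
$$\{x:x^\top Mx\ge(K+2)s\}\subset O(M_s/s).$$
The matrix $M_s/s$ is admissible. We have $\tr M_s\le\|M\|_F^2/s\le d/s$, and $M_s=0$ unless $s\le\sqrt d$. In the latter case
$$\tau(M_s/s)\le s^{-2}+d^{-1/4}s^{-1}\le2s^{-3/2}.$$
By (\ref{A8}), $\mu_G\{x^\top Mx\ge(K+2)s\}\le4\beta s^{-3/2}$ for all $s\ge1$. Integrating in $s$ yields
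\begin{equation}\label{A9}
\int\xi_M\,I(\xi_M>K+2)\,d\mu_G\le12(K+2)\beta.
\end{equation}

\emph{Step 3: the derivative.} Take $s=t\delta\xi$ in (\ref{2.4}), multiply by $e^{-t}\cos(\sqrt{2t}\,z)/\delta$, and integrate against $\lambda$. For $\xi\ge-1$ we get
$$a(z)\,\xi=\delta^{-1}L(z,\xi)+J(z,\xi),$$
where
\begin{align*}
L(z,\xi)&=\sum_{j=1}^r\frac{c_j}{j^2}\{u(z,1)-u(z,1+j^2\delta\xi)\},\\
J(z,\xi)&=\delta^{-1}\int_0^\infty e^{-t}\cos(\sqrt{2t}\,z)\Big(\int_0^{t\delta\xi}R\Big)\lambda(dt).
\end{align*}
The bound in (\ref{2.4}) and the inequality $te^{-t}\le e^{-t/2}$ give the first estimate below. The second follows from $0\le R\le1$ on $[0,\infty)$:
\begin{equation}\label{A10}
|J(z,\xi)|\le|\xi|\,T(\xi)\quad(\xi\ge-1),\qquad |J(z,\xi)|\le C\xi\quad(\xi\ge0).
\end{equation}
Now substitute $z=y^\top x$ and $\xi=\xi_M(x)$, and integrate against $\mu_G-\sigma$:
$$\tr\{H_G(y)M\}=\delta^{-1}\int L\,d\nu-\delta^{-1}\int_{\Sp\setminus G}L\,d\mu+\int J\,d\mu_G-\int J\,d\sigma.$$
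We bound the four integrals in turn. By (\ref{A2}) with $b=1$,
$$\Big|\int L\,d\nu\Big|\le CD(1+|y|^2/d).$$
By (\ref{2.2}), (\ref{A6}) and (\ref{A7}),
$$\int_{\Sp\setminus G}|L|\,d\mu\le CK\Big\{\mu(\Sp\setminus G)+\int T(\xi_M)\,d\mu\Big\}\le CK\beta.$$
Splitting at $\xi_M=K+2$ and using (\ref{A10}), (\ref{A7}) and (\ref{A9}),
$$\int|J|\,d\mu_G\le(K+2)\beta+C(K+2)\beta.$$
Finally, (\ref{A10}) and (\ref{A4}) imply $|J|\le C|\xi|^r$, as one sees by treating $|\xi|\le1$ and $\xi>1$ separately. Thus $\int|J|\,d\sigma\le Cd^{-r/8}\le C\beta$ by (\ref{A3}). Altogether,
$$|\tr\{H_G(y)M\}|\le Cr^4\beta(1+|y|^2/d).$$
This holds for every $y$ and every positive semidefinite $M$ with $\|M\|_F\le\sqrt d/2$, and $G$ depends on neither. Choose $M$ proportional to the positive part of $H_G(y)$, and then to its negative part. The theorem follows. \hfill$\Box$

\medskip
For Theorem 2 we need a lower bound on Gaussian averages.

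\begin{lemma}\label{lem3}
Let $\varrho$ be a finite positive measure on $(0,\infty)$ with density at least $c$ on $[1,2]$, and let $\phi(z)=\int\cos(\sqrt{2t}\,z)\,\varrho(dt)$. Let $\Psi$ be a bounded measurable map from $\Sp$ to a Euclidean space, and let $\nu'$ be a finite signed measure on $\Sp$. For every integer $\ell\ge1$,
$$E\Big\|\int\phi(\sqrt\ell\,g^\top x)\Psi(x)\,d\nu'(x)\Big\|_F^2\ge c'\ell^{-3}\Big\|\int x^{\otimes2\ell}\otimes\Psi(x)\,d\nu'(x)\Big\|_F^2,$$
where $c'>0$ depends only on $c$.
\end{lemma}

{\bf Proof.} By (F2), the left side equals $\sum_nb_n\|\int x^{\otimes n}\otimes\Psi\,d\nu'\|_F^2$, where $b_n=\{E\phi(\sqrt\ell\gamma){\rm He}_n(\gamma)\}^2/n!\ge0$. We keep only $n=2\ell$. Since $E\cos(\omega\gamma){\rm He}_{2\ell}(\gamma)=(-1)^\ell\omega^{2\ell}e^{-\omega^2/2}$,
$$b_{2\ell}=\frac1{(2\ell)!}\Big\{\int(2t\ell)^\ell e^{-t\ell}\varrho(dt)\Big\}^2\ge\frac{c^2}{e^2\ell^2}\,\frac{(2\ell/e)^{2\ell}}{(2\ell)!}\ge c'\ell^{-3}.$$
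Here we restricted the integral to $[1,1+1/\ell]$ and used Stirling's formula. \hfill$\Box$

\medskip
{\bf Proof of Theorem 2.} Let $r$ be the smallest even integer with $r\ge8A$. Then $r\le10A$ and $d^{-r/8}\le1/N$. Let $C_2\ge16$ be a constant, to be fixed below.

\emph{Case 1: $d\ge C_2r^8$.} Take $\beta$ and $G$ from Theorem \ref{thm1}, so that $\beta\le C_1r(D+1/N)$. We claim that
\begin{equation}\label{A11}
D+1/N\ge c_*r^{-8}\sqrt{d/N},
\end{equation}
with $c_*>0$ independent of $C_2$. This is clear if $\beta>1/2$, so assume $\mu(G)\ge1/2$.

Put $\Theta(x)=x^{\otimes2r}\otimes(xx^\top-I/d)$. With $\rho=x^\top x'$ we have
$$\langle\Theta(x),\Theta(x')\rangle=\rho^{2r}(\rho^2-1/d).$$
This is at least $2/3$ when $x=x'$, and at least $-d^{-r}$ always. The squared weights of $\mu_G$ sum to at least $\mu(G)^2/N\ge1/(4N)$. Hence
$$\Big\|\int\Theta\,d\mu_G\Big\|_F^2\ge\frac1{6N}-d^{-r}\ge\frac1{6N}-N^{-8}.$$
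By (F1) and $2r\le\sqrt d$,
$$\Big\|\int\Theta\,d\sigma\Big\|_F^2\le(2r/d)^r\le d^{-r/2}\le N^{-4}.$$
As $N\ge d\ge16\cdot8^8$, it follows that $\|\int\Theta\,d(\mu_G-\sigma)\|_F\ge1/(4\sqrt N)$.

Apply Lemma \ref{lem3} with $\phi=a$, $\ell=r$ and $\Psi(x)=xx^\top-I/d$, and then Theorem \ref{thm1} with $y=\sqrt r\,g$. We obtain
$$cr^{-3/2}\sqrt{d/N}\le\big\{d\,E\|H_G(\sqrt r\,g)\|_F^2\big\}^{1/2}\le Cr^5\beta\le Cr^6(D+1/N).$$
This proves (\ref{A11}).

Now fix $C_2=\max(16,2/c_*)$. Since $N\ge d\ge C_2r^8$,
$$1/N\le d^{-1}\sqrt{d/N}\le(c_*/2)\,r^{-8}\sqrt{d/N}.$$
Thus (\ref{A11}) gives $D\ge cA^{-8}\sqrt{d/N}$.

\emph{Case 2: $d<C_2r^8$.} Let $\ell=100d$. Then $\|\int x^{\otimes2\ell}d\mu\|_F^2=\iint(x^\top x')^{2\ell}d\mu\,d\mu\ge1/N$. By (F1), $d\ge3$ and $N\le e^d$,
$$\Big\|\int x^{\otimes2\ell}d\sigma\Big\|_F^2\le\exp\Big(-\sum_{i=0}^{\ell-1}\frac{d-1}{d+2i}\Big)\le201^{-(d-1)/2}\le\frac1{4N}.$$
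Apply Lemma \ref{lem3} with $\Psi=1$ and $\phi(z)=u(z,2)-u(z,1)$, which corresponds to $\varrho(dt)=(e^{-t}-e^{-2t})\lambda(dt)$. Together with Lemma \ref{lem1}, this gives
$$\frac{c}{\ell^3N}\le E\Big|\int\phi(\sqrt\ell\,g^\top x)\,d\nu(x)\Big|^2\le C\ell^2D^2.$$
Hence $D\ge cd^{-3}\sqrt{d/N}$. In the present case $d\le CA^8$, so $D\ge cA^{-24}\sqrt{d/N}$. \hfill$\Box$

\medskip
The remaining proofs use two more lemmas.

\begin{lemma}\label{lem4}
Let $1\le p<2$ and $0<\eps\le1$. If $V:\R^d\to\R^N$ satisfies (\ref{4.1}), then some $\mu$ supported on at most $N$ points has $D_p(\mu)\le3\eps$. Conversely, if such a $\mu$ has $D_p(\mu)\le\eps/10$, then some $V:\R^d\to\R^N$ satisfies (\ref{4.1}).
\end{lemma}

{\bf Proof.} Let $v_i$ be the nonzero rows of $V$, and let $\mu$ be proportional to $\sum_i|v_i|^p\delta_{v_i/|v_i|}$. The function $\alpha\mapsto\int|\sqrt d\,\alpha^\top x|^pd\mu$ has $\sigma$-mean $\kappa_p\le1$. The ratio of its maximum to its minimum is at most $(1+\eps)^2\le1+3\eps$. This gives the first claim.

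Conversely, for $\mu=\sum_iw_i\delta_{x_i}$ take rows proportional to $w_i^{1/p}x_i$. Since $\kappa_p\ge1/3$, the same ratio is at most $(1+0.3\eps)/(1-0.3\eps)\le1+\eps$. \hfill$\Box$

\begin{lemma}\label{lem5}
Let $N\ge3$, $b\ge1$ and $1/N\le\eta\le4$. Let $\mathcal F$ be a class of at most $N^{Cd}$ functions with $\|f\|_\infty\le b$ and $\|f\|_{L^2(P)}\le\eta$. Suppose that for all $0<\eps\le1$ it can be covered by $(C/\eps)^{Cd}$ balls of radius $\eps$ in $L^2(P)$. Then, for independent $X_1,\dots,X_n$ with law $P$,
$$E\max_{f\in\mathcal F}\Big|\sum_{i\le n}\{f(X_i)-Pf\}\Big|\le C'\eta\sqrt{nd\log(8/\eta)}+C'bd\log^2N,$$
where $C'$ depends only on $C$.
\end{lemma}

{\bf Proof.} Let $j_0=\lceil\log_2N\rceil$. For $1\le j\le j_0$ choose a $2^{-j}\eta$-net of $\mathcal F$, contained in $\mathcal F$, whose cardinality has logarithm $O(d\{j+\log(8/\eta)\})$. Let $f_j$ be a point of this net nearest to $f$, and put $f_0=0$. Then
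$$f=\sum_{j=1}^{j_0}(f_j-f_{j-1})+(f-f_{j_0}).$$
The $j$th difference has $L^2(P)$ norm at most $3\cdot2^{-j}\eta$ and ranges over $\exp O(d\{j+\log(8/\eta)\})$ functions. The last term has norm at most $\eta/N$ and ranges over at most $N^{Cd}$ functions. All terms are bounded by $2b$. Apply (F4) to each of them and sum. \hfill$\Box$

\medskip
{\bf Proof of Theorem 3.} If $p=0$, let $\mathcal H$ be the class of indicators of intersections of two half-spaces, open or closed. If $1\le p<2$, let $\mathcal H$ consist of the functions $f_\alpha(x)=|\sqrt d\,\alpha^\top x|^p$, $\alpha\in\Sp$. In all cases $D\le2\sup_{f\in\mathcal H}|\int f\,d\nu|$.

Suppose first that $A<40$. For $p=0$, use (F3). For $p\ge1$ and $N\ge C_0d$, use (F5) and Lemma \ref{lem4}. For $p\ge1$ and $d\le N<C_0d$, the uniform measure on an orthonormal basis has $D_p\le1$, which suffices.

Now let $A\ge40$ and $k=\lfloor A/20\rfloor\ge2$, so that $3^{20k}\le d^{20k}\le N$. We sample most points uniformly, and use the rest to cancel their error on polynomials of degree at most $k$.

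\emph{Step 1: properties of $\mathcal H$.} Each $f\in\mathcal H$ has $\|f\|_\infty\le d$ and $\|f\|_{L^2(\sigma)}\le2$. For $p\ge1$, the inequality $||z|^p-|z'|^p|\le2|z-z'|(1+|z|+|z'|)$ and (F1) give
$$\|f_\alpha-f_{\alpha'}\|_{L^2(\sigma)}\le C|\alpha-\alpha'|,\qquad \|f_\alpha-f_{\alpha'}\|_\infty\le6d|\alpha-\alpha'|.$$
Together with (F3), this shows that $\mathcal H$ satisfies the covering condition of Lemma \ref{lem5} in $L^2(\sigma)$ in all cases.

There is also a subclass $\mathcal H_0$ of at most $N^{Cd}$ functions such that, for every $\mu$,
\begin{equation}\label{A12}
\sup_{f\in\mathcal H}\Big|\int f\,d\nu\Big|\le\max_{f\in\mathcal H_0}\Big|\int f\,d\nu\Big|+\frac1N.
\end{equation}
For $p\ge1$, restrict $\alpha$ to an $N^{-3}$-net of $\Sp$. For $p=0$, use half-spaces $\{\alpha^\top x\le s\}$ with $\alpha$ in such a net and $s\in N^{-3}\mathbb Z\cap[-3,3]$. On $\Sp$, every half-space lies between two of these whose $\sigma$-measures differ by at most $6\sqrt dN^{-3}$, by (F1). This gives (\ref{A12}).

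Let $\Pi$ be the orthogonal projection of $L^2(\sigma)$ onto the polynomials of degree at most $k$. By (F1), every Lipschitz function $f$ satisfies
$$\|f-\Pi f\|_{L^2(\sigma)}\le\|\nabla f\|_{L^2(\sigma)}/\sqrt{kd}.$$
For $p\ge1$ we have $\|\nabla f_\alpha\|_{L^2(\sigma)}^2\le8d$. For $p=0$, replace each of the two half-space indicators by a linear ramp of width $w=k^{-1/2}$ in the variable $\sqrt d\,\alpha^\top x$. This changes their product by at most $2\sqrt w$ in $L^2(\sigma)$, and the gradient of the new product has norm at most $2\sqrt{d/w}$. In both cases
\begin{equation}\label{A13}
\|f-\Pi f\|_{L^2(\sigma)}\le4k^{-1/4}\qquad\text{for all }f\in\mathcal H.
\end{equation}
Let $e_1=1,e_2,\dots,e_m$ be an orthonormal basis of the range of $\Pi$. Then $m\le d^{2k}\le N^{1/10}$. By rotation invariance $\sum_le_l^2\equiv m$, so $\|q\|_\infty\le\sqrt m\,\|q\|_{L^2(\sigma)}$ for $q$ in this range. In particular $\|f-\Pi f\|_\infty\le d+2\sqrt m\le3N^{1/20}$ for $f\in\mathcal H$.

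\emph{Step 2: the first sample.} Let $n_2=\lceil N/k\rceil$ and $n_1=N-n_2$. Draw $X_1,\dots,X_{n_1}$ independently from $\sigma$, and put
$$S(x)=\sum_{i\le n_1}\sum_{l=2}^me_l(X_i)e_l(x).$$
Then $E\|S\|_{L^2(\sigma)}^2\le Nm$, so $E\|S\|_\infty\le m\sqrt N\le N^{3/5}$. The functions $f-\Pi f$ have $\sigma$-mean zero, and they inherit the covering condition because $f\mapsto f-\Pi f$ is a contraction in $L^2(\sigma)$. By (\ref{A13}), Lemma \ref{lem5} and Markov's inequality, we can fix a realization with $\|S\|_\infty\le3N^{3/5}\le n_2$ and
\begin{equation}\label{A14}
\max_{f\in\mathcal H_0}\Big|\sum_{i\le n_1}(f-\Pi f)(X_i)\Big|\le Ck^{-1/4}\sqrt{Nd\log(2k)}+CN^{1/10}\log^2N.
\end{equation}

\emph{Step 3: the second sample.} Since $\int S\,d\sigma=0$ and $|S|\le n_2$, the measure $P=(1-S/n_2)\sigma$ is a probability measure with $P\le2\sigma$. Draw $Y_1,\dots,Y_{n_2}$ independently from $P$. By Lemma \ref{lem5} with $\eta=4$, we can fix a realization with
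\begin{equation}\label{A15}
\max_{f\in\mathcal H_0}\Big|\sum_{j\le n_2}\{f(Y_j)-Pf\}\Big|\le C\sqrt{Nd/k}+CN^{1/10}\log^2N.
\end{equation}
Let $\mu$ give weight $1/N$ to each $X_i$ and each $Y_j$. We have $\int fS\,d\sigma=\sum_i\{\Pi f(X_i)-\int f\,d\sigma\}$, and therefore
$$N\int f\,d\nu=\sum_{i\le n_1}(f-\Pi f)(X_i)+\sum_{j\le n_2}\{f(Y_j)-Pf\}.$$
As $k\le\log N$, we have $N^{1/10}\log^2N\le C\sqrt N/k$. Combining (\ref{A12}), (\ref{A14}) and (\ref{A15}),
$$D\le Ck^{-1/4}\sqrt{\log(2k)}\,\sqrt{d/N}\le CA^{-1/5}\sqrt{d/N}.$$
This completes the proof. \hfill$\Box$

\medskip
{\bf Proof of Theorem 4.} Let $N$ be any of the three numbers. Then $N\ge d$. For $N_p$ this holds because $V$ is injective. In the other two cases, fewer than $d$ points are all orthogonal to some $\alpha\in\Sp$, which forces $D_{\rm cap}\ge1/2$ and $D_{\rm ang}=1$.

For the lower bound we may assume $N\le d/\eps^2$. Then $N\le de^{d/2}\le e^d$ and $A\le2B$. Theorem \ref{thm2}, with Lemma \ref{lem4} in the case of $N_p$, gives $3\eps\ge c(2B)^{-24}\sqrt{d/N}$. This is the lower bound.

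For the upper bound take $N=\lceil C_3B^{-2/5}d/\eps^2\rceil$ with $C_3\ge1$. Since $B\le2+\log(1/\eps)\le1/\eps$, we have $N\ge d/\eps$, and hence $A\ge B/2$. Theorem \ref{thm3} provides a measure with $D\le C\eps/\sqrt{C_3}$, which is at most $\eps/10$ when $C_3$ is large. For $N_p$, apply Lemma \ref{lem4} once more. \hfill$\Box$

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt}
\item Beck, J. (1984). Sums of distances between points on a sphere: an application of the theory of irregularities of distribution to discrete geometry. \emph{Mathematika} 31.
\item Bilyk, D. and Lacey, M. (2017). One-bit sensing, discrepancy and Stolarsky's principle. \emph{Sb. Math.} 208.
\item Borwein, P., Erd\'elyi, T. and K\'os, G. (1999). Littlewood-type problems on $[0,1]$. \emph{Proc. London Math. Soc.} 79.
\item Bourgain, J., Lindenstrauss, J. and Milman, V. (1989). Approximation of zonoids by zonotopes. \emph{Acta Math.} 162.
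\item Brauchart, J. S., Dick, J. and Pillichshammer, F. (2026). Spherical cap $L_2$ discrepancy: blessing of dimensionality and a distance-kernel variant. arXiv:2604.21340.
\item Dick, J. (2026). Preprint on the Novak--Wo\'zniakowski conjecture for the inverse star discrepancy (cited from memory).
\item Dunagan, J. and Vempala, S. (2004). Optimal outlier removal in high-dimensional spaces. \emph{J. Comput. System Sci.} 68.
\item Escanciano, J. C. (2006). A consistent diagnostic test for regression models using projections. \emph{Econometric Theory} 22.
\item Figiel, T., Lindenstrauss, J. and Milman, V. (1977). The dimension of almost spherical sections of convex bodies. \emph{Acta Math.} 139.
\item Gordon, Y. (1985). Some inequalities for Gaussian processes and applications. \emph{Israel J. Math.} 50.
\item Heinrich, S., Novak, E., Wasilkowski, G. W. and Wo\'zniakowski, H. (2001). The inverse of the star-discrepancy depends linearly on the dimension. \emph{Acta Arith.} 96.
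\item Hinrichs, A. (2004). Covering numbers, Vapnik--\v{C}ervonenkis classes and bounds for the star-discrepancy. \emph{J. Complexity} 20.
\item Janson, S. (1997). \emph{Gaussian Hilbert Spaces}. Cambridge University Press.
\item Li, Y. (2026). Preprint on lower bounds for $\ell_p$ subspace embeddings (cited from memory).
\item Li, Y., Wang, R. and Woodruff, D. P. (2021). Tight bounds for the subspace sketch problem with applications. \emph{SIAM J. Comput.} 50.
\item Matou\v{s}ek, J. (1996). Improved upper bounds for approximation by zonotopes. \emph{Acta Math.} 177.
\item Oymak, S. and Recht, B. (2015). Near-optimal bounds for binary embeddings of arbitrary sets. arXiv:1512.04433.
\item Paouris, G., Valettas, P. and Zinn, J. (2017). Random version of Dvoretzky's theorem in $\ell_p^n$. \emph{Stochastic Process. Appl.} 127.
\item Plan, Y. and Vershynin, R. (2014). Dimension reduction by random hyperplane tessellations. \emph{Discrete Comput. Geom.} 51.
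\item Siegel, J. W. (2025). Optimal approximation of zonoids and uniform approximation by shallow neural networks. \emph{Constr. Approx.}
\item Stolarsky, K. B. (1973). Sums of distances between points on a sphere. II. \emph{Proc. Amer. Math. Soc.} 41.
\item Subag, E. (2021). Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.} 74.
\item Tan, F., Jiang, X., Guo, X. and Zhu, L. (2018). Testing heteroscedasticity for regression models based on projections. arXiv:1808.02671.
\item van der Vaart, A. W. and Wellner, J. A. (1996). \emph{Weak Convergence and Empirical Processes}. Springer.
\item Welch, L. R. (1974). Lower bounds on the maximum cross correlation of signals. \emph{IEEE Trans. Inform. Theory} 20.
\end{list}
}

\end{document}
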